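\documentclass{amsart}
\usepackage[left=2.65cm,right=2.65cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
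\newcommand{\bn}{\mathbf n}
\newcommand{\Pl}{P_{\mathrm{lin}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[An isolated steady Euler flow in $\RR^3$]{An isolated steady Euler flow\\ in a bounded domain of $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth bounded domain in Euclidean three-space carrying a smooth steady solution of the incompressible Euler equations that is isolated in the $C^1$-topology: its constant multiples are the only steady flows nearby. Smooth isolated steady states in three dimensions were previously obtained on specially designed Riemannian manifolds, by means of Anosov dynamics. Our example is instead integrable. A helicity identity forces every nearby steady flow to be axisymmetric, and the two free functions of the Grad--Shafranov equation are then eliminated by a second order obstruction built into the shape of the domain.
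\end{abstract}

\maketitle

\section{Introduction}

A steady Euler flow in a bounded domain $\Omega\subset\RR^3$ is a vector field $v\in C^1(\overline\Omega)$, tangent to the boundary, such that
\begin{equation}\label{E.Euler}
v\times\curl v=\nabla F\,,\qquad \Div v=0
\end{equation}
for some function $F$, called the Bernoulli function. The same equations govern magnetohydrostatic equilibria. Their solutions tend to come in large families, and it is a basic question whether they always do.

In two dimensions the source of these families is the free function in the equation $\Delta\psi=f(\psi)$ for the stream function. Near a nondegenerate solution it produces an infinite-dimensional set of steady states, as in the work of Choffrut and \v Sver\'ak~\cite{CS}; see also~\cite{CDG,EH}. Rigidity theorems such as~\cite{HN} force a flow to be symmetric, but leave its profile arbitrary. Drivas and Elgindi~\cite[Problem 1]{DE} conjectured that regular planar steady states are never isolated, and the existence of isolated states is asked again in~\cite[Problem 3.2]{El}. Enciso, Fern\'andez and Nualart~\cite{EFN} have recently found planar equilibria that are isolated in the $L^\infty$ norm of the vorticity. These have discontinuous vorticity, and the roughness of the vorticity law is what drives the argument.

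In three dimensions the relevant notion was considered by Enciso, Kepplinger and Peralta-Salas~\cite{EKP}.

\begin{definition*}
A steady flow $u$ is \emph{isolated in $C^1$} if there is $\ep>0$ such that every steady flow $v$ with $\|v-u\|_{C^1}<\ep$ is a constant multiple of $u$.
\end{definition*}

They proved that isolated flows exist on certain closed Riemannian $3$-manifolds. Their flows are Anosov, so nearby fields have no first integrals, and the metric is chosen to make a curl eigenvalue simple. Neither ingredient is at our disposal in a Euclidean domain. For the flat metric the result of~\cite{EKP} is weaker: on $\TT^3$, the \emph{analytic} steady flows near some ABC flows lie in a six-dimensional space. To our knowledge, no smooth isolated steady flow was known for the Euclidean equations in three dimensions. Our main result provides one.

\begin{theorem}\label{T.main}
There exist a bounded domain $\Omega\subset\RR^3$ with $C^\infty$ boundary, diffeomorphic to $\TT^2\times(0,1)$, and a nowhere vanishing steady Euler flow $u\in C^\infty(\overline\Omega)$ that is isolated in $C^1$.
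\end{theorem}

No symmetry and no regularity beyond $C^1$ are required of the competing flows. Equivalently, $u$ is a magnetohydrostatic equilibrium with nested toroidal pressure surfaces that cannot be deformed inside its vessel.

The flow $u$ is axisymmetric. This may seem the worst place to look, since axisymmetric flows solve the Grad--Shafranov equation, which contains two free functions. We denote this pair by $P$ and call it the profile. The idea is that a channel which is exactly choked accepts only one side of a hypersurface in the space of profiles. Schematically, two such channels placed in series impose equations
\[
t_1^2=\ell(\dot P)-\|\dot P\|_{L^2}^2\,,\qquad t_2^2=-\ell(\dot P)
\]
on the variation $\dot P$ of the profile, where $\ell$ is linear and $t_1,t_2$ are the amplitudes of the critical modes. Adding them gives $\dot P=0$. We show that finitely many choked channels, each followed by a thin wavy tail, can be arranged to produce an obstruction of this kind.

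One must also exclude nearby flows without symmetry. This is a local question in the spirit of Grad's conjecture~\cite{Gr}, whose general form is now known to be false~\cite{GLT,La}. We use the following criterion. Let $(r,\theta,z)$ be cylindrical coordinates and $K:=re_\theta$. For an axisymmetric domain $\Omega$, let $\cW(\Omega)$ consist of the $L^2$ fields on $\Omega$ whose extension by zero is divergence-free and whose cylindrical components have zero average in $\theta$. Such a field $w$ is the curl of $A_w:=\pd_\theta^{-1}(w\times K)$, and its helicity is $\cH(w):=\int A_w\cdot w$.

\begin{theorem}\label{T.sym}
Let $u$ be a smooth axisymmetric steady flow in a smooth bounded axisymmetric domain $\Omega$, with $\nabla F\neq0$ on $\overline\Omega$. For a constant $\gamma$, set
\[
N:=\frac{\nabla F}{|\nabla F|}\,,\qquad a:=N\times(\curl u-\gamma u)\,,\qquad \sigma:=[u,N]\cdot a\,.
\]
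Suppose that $\sigma>0$ on $\overline\Omega$ and that, for some $c>0$,
\begin{equation}\label{E.Q}
\cQ_u(w):=\int_\Omega\Big(|w|^2-\frac{(a\cdot w)^2}{\sigma}\Big)-\gamma\cH(w)\geq c\|w\|_{L^2}^2\qquad\text{for all }w\in\cW(\Omega)\,.
\end{equation}
Then every steady flow in $\Omega$ that is sufficiently $C^1$-close to $u$ is axisymmetric.
\end{theorem}

Several ideas below have classical antecedents. Theorem~\ref{T.sym} combines the energy principle of~\cite{BFKK}, the stabilizing effect of shear~\cite{Ne} and the comparison of energy with helicity~\cite{Ta}, in a form that involves only one derivative of the flow. Rigidity through a definite quadratic form attached to the cokernel is familiar from linearization instability in relativity~\cite{FM} and from the prestress stability of frameworks~\cite{CW}, whose terminology we borrow. Our choked channel is a critical swirling flow in the sense of Benjamin~\cite{Be}. That special geometries can determine the Grad--Shafranov profile was shown, for an inverse problem in domains with corners, by Beretta and Vogelius~\cite{BV}. The domain is an essential part of our construction: we make no claim about a prescribed domain, about $\TT^3$, or about the planar conjecture.

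In Section~\ref{S.main} we derive Theorem~\ref{T.main} from Theorem~\ref{T.sym} and an existence statement, Proposition~\ref{P.exist}. Theorem~\ref{T.sym} is proved in Section~\ref{S.sym}. The proposition is the technical part of the paper. It occupies Sections~\ref{S.core} and~\ref{S.neck}, with the analysis of the thin tails left to an Appendix.

\section{Prestressed steady states: proof of Theorem~\ref{T.main}}\label{S.main}

An axisymmetric divergence-free field can be written as
\[
u=\frac1r\big(\psi_re_z-\psi_ze_r+Ce_\theta\big)\,.
\]
Suppose that $\psi$ has no critical points and that its level curves in the half-plane $\{r>0\}$ are connected. Then $u$ is steady if and only if $C$ and $F$ are functions of $\psi$ and
\begin{equation}\label{E.GS}
\Div\Big(\frac{\nabla\psi}{r}\Big)=rF'(\psi)-\frac1rH'(\psi)\,,\qquad H:=\tfrac12C^2\,,
\end{equation}
where the operators are those of the $(r,z)$-plane. In this case
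\begin{equation}\label{E.curl}
\curl u=C'u-F'K\,.
\end{equation}
We normalize the range of $\psi$ to be $I:=[0,1]$. The \emph{profile} is $P:=(F,H):I\to\RR^2$, taken modulo constants. We represent it by its element with zero mean, and write $L^2_0$ for the space of square integrable profiles.

A \emph{channel} is a smooth embedding $\Xi(x,y)$ of $\RR\times I$, or of the product of a circle and $I$, into the half-plane. In the second case it is \emph{closed}. We always extend $\Xi$ slightly across the walls $y=0,1$. We describe $\psi$ through its level curves, by a function $Y(x,s)$ with $Y_s>0$ and $\psi(\Xi(x,Y(x,s)))=s$. Equation~\eqref{E.GS} is the Euler--Lagrange equation of $\int(|\nabla\psi|^2/2r+rF-H/r)\,dr\,dz=\int\cL\,dx\,ds$, where
\begin{equation}\label{E.Lag}
\cL=\frac{\mathsf A(x,Y)\,n\cdot n}{2Y_s}+\rho(x,Y)\cdot P(s)\,Y_s\,,\qquad n:=(-Y_x,1)\,,
\end{equation}
\[
\mathsf A:=\frac{|\det D\Xi|}{r}(D\Xi^TD\Xi)^{-1}\,,\qquad \rho:=|\det D\Xi|\,\be(r)\,,\qquad \be(r):=(r,-1/r)\,.
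\]
Thus~\eqref{E.GS} becomes the elliptic equation
\[
\cE(Y,P):=\cL_Y-\pd_x\cL_{Y_x}-\pd_s\cL_{Y_s}=0\,.
\]
The advantage of these variables is that $P$ enters linearly and is not composed with the unknown. The boundary values of $Y$ fix the fluid domain. We denote by $L:=D_Y\cE$ the linearized operator with Dirichlet conditions, which is symmetric for the product $\langle\cdot,\cdot\rangle$ of $L^2(dx\,ds)$.

\begin{definition}
A smooth solution $(Y,P)$ in a closed channel is \emph{prestressed} if there is a smooth function $\vp$, vanishing for $s=0,1$, with the following two properties. The functional $\cG:=\langle\cE(\cdot,\cdot),\vp\rangle$ has a critical point at $(Y,P)$, and there is $c>0$ such that
\[
D^2\cG(\dot Y,\dot P)\geq c\big(\|\dot Y\|_{H^1}^2+\|\dot P\|_{L^2}^2\big)
\]
for all $(\dot Y,\dot P)\in H^1_0\times L^2_0$ in the kernel of $D\cE(Y,P)$.
\end{definition}

\begin{proposition}\label{P.exist}
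There is a prestressed solution in a closed channel such that $F'>0$, $H''>0$, $H'(s_1)=0$ for some $s_1\in(0,1)$, and the flow $u$ with swirl
\[
C(s)=\operatorname{sign}(s-s_1)\sqrt{2(H(s)-H(s_1))}
\]
satisfies the hypotheses of Theorem~\ref{T.sym} with $\gamma=\frac12$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Let $u$ be this flow and $\Omega$ its domain. The function $C$ is smooth because $H''>0$, so $u$ is smooth, and $u\neq0$ because $\nabla\psi\neq0$.

Let $v$ be a steady flow that is $C^1$-close to $u$. It is axisymmetric by Theorem~\ref{T.sym}. After multiplying $v$ by a constant close to $1$, we may assume that its stream function equals $0$ and $1$ on the two boundary components. Then $v$ corresponds to a solution $(Y+\dot Y,P+\dot P)$ of $\cE=0$, where $\dot Y$ vanishes on the boundary and $\ep:=\|\dot Y\|_{C^1}+\|\dot P\|_{C^0}$ is small. Put $m:=\|\dot Y\|_{H^1}+\|\dot P\|_{L^2}$.

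The weak form of $\cE$ is a smooth pointwise function of $(Y,\nabla Y,P)$, so Taylor's formula gives
\[
\|D\cE(\dot Y,\dot P)\|_{H^{-1}}=O(\ep m)\,,\qquad 0=\cG(Y+\dot Y,P+\dot P)=\tfrac12D^2\cG(\dot Y,\dot P)+O(\ep m^2)\,.
\]
Since $L:H^1_0\to H^{-1}$ is Fredholm, $D\cE$ has closed range. The first estimate therefore places $(\dot Y,\dot P)$ at distance $O(\ep m)$ from the kernel of $D\cE$, and the second one yields $cm^2\leq O(\ep m^2)$. Hence $m=0$.

It follows that $v$ has the same stream function as $u$ and that its swirl satisfies $\widetilde C^2=C^2+c_1$ for a constant $c_1$. Evaluating at $s_1$ gives $c_1\geq0$. Being close to $C$, the function $\widetilde C$ changes sign, so $c_1\leq0$. Thus $|\widetilde C|=|C|$, and the signs agree on each side of $s_1$ by continuity. We conclude that $v=u$.
\end{proof}

\begin{remark}
The zero of the swirl cannot be dispensed with. If $C$ never vanishes, replacing $C^2$ by $C^2+c_1$ gives a curve of steady flows in the same domain.
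\end{remark}

\section{Nearby flows are axisymmetric: proof of Theorem~\ref{T.sym}}\label{S.sym}

Let $v$ be a steady flow that is $C^1$-close to $u$, with vorticity $\omega$ and Bernoulli function $F_v$. We keep the smooth field $N$ associated with $u$, and set
\[
E:=\omega-\gamma v\,,\qquad a_v:=N\times E\,,\qquad\sigma_v:=[v,N]\cdot a_v\,,\qquad J:=N\cdot\nabla F_v=N\cdot(v\times\omega)\,.
\]
These quantities are uniformly close to those of $u$. In particular $\sigma_v>0$ and $J>0$, so we can write
\[
K=fN+f_1v+f_2\omega\,.
\]
We have to show that the field $w:=[v,K]=-\pd_\theta v$, which belongs to $\cW(\Omega)$, is zero.

The flow of $v$ preserves the volume, the function $F_v$ and the fields $v$ and $\omega$. For $C^1$ solutions, the invariance of $\omega$ follows by taking the exterior derivative of Kelvin's identity in the sense of distributions. Hence $f,f_1,f_2$ are continuously differentiable along trajectories. Denoting this derivative by a dot,
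\[
w=\dot fN+f[v,N]+\dot f_1v+\dot f_2\omega\,,\qquad w\cdot\nabla F_v=(K\cdot\nabla F_v)\dot{}=(fJ)\dot{}\,.
\]
With $h:=f_1+\gamma f_2$ we find that
\[
K\times E=fa_v+h\nabla F_v\,,\qquad a_v\cdot w=f\sigma_v-\dot hJ\,,
\]
and therefore
\begin{equation}\label{E.key}
(K\times E)\cdot w=2f\,a_v\cdot w-f^2\sigma_v+(hfJ)\dot{}\;\leq\;\frac{(a_v\cdot w)^2}{\sigma_v}+(hfJ)\dot{}\,.
\end{equation}

Let us integrate this over $\Omega$. The last term contributes nothing. As $K$ is a Killing field, $K\times\omega=\nabla(K\cdot v)+w$, so $\int(K\times\omega)\cdot w=\|w\|_{L^2}^2$. Moreover, $K\times v$ differs from $A_w$ by an axisymmetric field, so $\int(K\times v)\cdot w=\cH(w)$. We arrive at
\[
\|w\|_{L^2}^2-\gamma\cH(w)-\int_\Omega\frac{(a_v\cdot w)^2}{\sigma_v}\leq0\,.
\]
By~\eqref{E.Q}, the left hand side is at least $\frac c2\|w\|_{L^2}^2$ when $v$ is close enough to $u$. Thus $w=0$, and the theorem follows.\qed

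\medskip
From now on $\gamma=\frac12$ in the definitions of $a$, $\sigma$ and $\cQ_u$. To compute $\sigma$ we will use the second fundamental form $\mathrm{II}(X,X'):=\nabla_XN\cdot X'$ of the level surfaces of $F$. Since $u$ and $a$ are tangent to them,
\begin{equation}\label{E.sigma}
\sigma=(N\times\curl u)\cdot a+2\,\mathrm{II}(u,a)\,.
\end{equation}

\section{A critical channel}\label{S.core}

In this section we construct an infinite channel whose flow is degenerate with respect to axisymmetric perturbations and yet satisfies~\eqref{E.Q}.

We say that a channel is \emph{$\delta$-thin} at $x_0$ if, on $[x_0-1,x_0+1]\times I$, it is a map $\delta$-close to the identity in $C^{20}$ followed by a similarity of ratio $h<\delta$. It is \emph{vertically} $\delta$-thin if the linear part of the similarity is $(r,z)=h(y,x)$. At a $\delta$-thin point with $r$ in a fixed compact range, $r\mathsf A-\mathrm{Id}$ and $\rho$ are $O(\delta)$. So $Y=s$ solves the equation there up to $O(\delta)$, with $L=-r^{-1}\Delta+O(\delta)$.

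\begin{lemma}\label{L.core}
There are a channel $\Xi_0:\RR\times I\to\{r>0\}$, a radius $r_0$ and a profile $\Pl=(\beta's,\frac12(s-s_0)^2)$, with $\beta'>0$ and $0<s_0<1$, such that:
\begin{enumerate}
\item For each $\delta>0$, $\Xi_0$ is vertically $\delta$-thin and contained in $\{|r-r_0|<\delta\}$ for large $|x|$.
\item $Y=s$ solves $\cE(Y,\Pl)=0$, and the bounded kernel of $L$ is spanned by a positive function $\vp_0$.
\item The flow $u_0$ with $C=s-s_0$, in the corresponding solid of revolution $\Omega_0$, satisfies $\sigma>0$, $|a|^2\leq\frac23\sigma$ and $\cQ_{u_0}(w)\geq c_0\|w\|_{L^2}^2$ on $\cW(\Omega_0)$, for some $c_0\in(0,\frac14)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: The channel.} Take a large $R$, and let $y:=r-R$ and $r_\pm:=R\pm(\frac\pi2+R^{-2})$. In this proof the implicit constants are independent of $R$. If $Z''-Z'/r+Z=0$, the function $f:=Z'\sqrt{R/r}$ solves $f''+(1+\frac1{4r^2})f=0$. We choose $Z$ with $f(R)=1$ and $f'(R)=0$, so that on $[r_-,r_+]$
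\[
Z'=\sqrt{r/R}\,\big(\cos y+O(R^{-2})\big)\,,\qquad Z=\sin y+O(R^{-1})\,.
\]
Let $r_0$ be the zero of $Z$ in this interval. Fix $\beta=\beta_0R^{-3}$, where $\beta_0$ is an absolute constant so large that $Z'+2\beta r\geq R^{-2}$ on $[r_-,r_+]$. Let $s_\pm=\pm1+O(R^{-1})$ be the values of $Z+\beta r^2$ at $r_\pm$.

Given $k>0$, very small in terms of $R$, let $W$ solve $W''-W'/r+(1+k^2)W=0$ with the Cauchy data of $Z$ at $r_0$. For $\ep>0$ we set
\[
\psi:=Z+\beta r^2+m(z)W\,,\qquad m:=\ep\cosh kz\,,\qquad D_0:=\{r_-<r<r_+,\ s_-<\psi<s_+\}\,.
\]
This solves~\eqref{E.GS} with $C=\psi$ and $F=\beta\psi$.

We claim that $\psi_r\geq\frac12R^{-2}(1+m)$ on $\overline{D_0}$. This is clear where $W'\geq R^{-2}$. Elsewhere $r$ is within $O(R^{-2})$ of $r_\pm$, so $W\approx\pm1$ and $Z+\beta r^2=s_\pm+O(R^{-4})$. The definition of $D_0$ then forces $m=O(R^{-4})$, and the claim follows. As $\psi(r_-,z)<s_-$ and $\psi(r_+,z)>s_+$, each horizontal section of $D_0$ is an interval, which shrinks to $r_0$ as $|z|\to\infty$.

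The first Dirichlet eigenvalue of $-r\Div(r^{-1}\nabla)$ on $D_0$ is continuous in $\ep$ and tends to infinity as $\ep\to\infty$. As $\ep\to0$ it tends to the first eigenvalue of $-\pd_r^2+\frac3{4r^2}$ on $(r_-,r_+)$, which is
\[
1-\Big(\frac4\pi-\frac34\Big)R^{-2}+O(R^{-3})<1\,.
\]
We choose $\ep$ so that the eigenvalue equals $1$. Let $\Xi_0(x,s)$ be the point at height $z(x)$ where $\psi=s_-+s(s_+-s_-)$, with $dz/dx=(s_+-s_-)/\psi_r(r_0,z)$. Dividing the flow by $s_+-s_-$ we get~(1) and~(2). For~(2), note that bounded solutions of $L\vp=0$ decay exponentially in $x$ by~(1), so they are first eigenfunctions.

\emph{Step 2: The coefficients of $\cQ_{u_0}$.} Statement~(3) does not change when the flow is rescaled, so we use the original normalization. Since $mW$ is bounded on $D_0$, as $k\to0$ the slope and the curvature of the level curves of $\psi$ tend to zero, uniformly in $\ep$ and $z$. We take $k$ so small that the errors due to $k\neq0$ have relative size $O(R^{-2})$. In components $(r,\theta,z)$, put
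\[
\bt_0:=(0,\sin y,\cos y)\,,\qquad \bn_0:=e_r\times\bt_0=(0,-\cos y,\sin y)\,.
\]
Then $\omega:=\curl u_0=u_0-\beta K$ equals $(1+m)R^{-1}(\bt_0+O(R^{-1}))$, and $a=\frac12N\times(\omega-\beta K)$. Also $|\beta K|/|\omega|=\varrho+O(R^{-2})$ with $\varrho(z):=\beta R^2/(1+m)=O(R^{-1})$, and $\mathrm{II}=R^{-1}e_\theta\otimes e_\theta+O(R^{-2})$. By~\eqref{E.sigma},
\[
\sigma=\frac{|\omega|^2}2\Big(1-\varrho\sin y-\frac{\sin2y}R+O(R^{-2})\Big)\,,\qquad |a|^2=\frac{|\omega|^2}4\big(1-2\varrho\sin y+O(R^{-2})\big)\,.
\]
Hence $2|a|^2/\sigma=1+d+O(R^{-2})$, where $d:=R^{-1}\sin2y-\varrho\sin y$ is \emph{odd} in $y$. This proves the first two assertions in~(3). With $\hat a:=a/|a|=\bn_0+O(R^{-1})$, we have
\[
2\cQ_{u_0}(w)=\|w\|^2-\cH(w)+\int\big(|w\times\hat a|^2-d\,(w\cdot\hat a)^2\big)+O(R^{-2})\|w\|^2\,.
\]

Extend $w$ by zero to the shell $r_-<r<r_+$. We transfer it, as a flux $2$-form, to the flat slab with coordinates $(y,\vartheta,z)$, where $\vartheta=R\theta$ and $y$ is rescaled by a factor $1+O(R^{-2})$ so that $|y|<\frac\pi2$. The new field, still called $w$, is divergence-free and has the same helicity. The Euclidean energy density becomes $|w|^2+\frac yR(w_\vartheta^2-w_y^2-w_z^2)+O(R^{-2})|w|^2$. So, with all norms now computed in the slab,
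\begin{equation}\label{E.slab}
2\cQ_{u_0}(w)\geq T(w)+\int Mw\cdot w-O(R^{-2})\|w\|^2\,,\qquad T(w):=\|w\|^2-\cH(w)+\tfrac12\|w\cdot\bt_0\|^2\,,
\end{equation}
where $M:=\frac yR\operatorname{diag}(-1,1,-1)-d\,\bn_0\otimes\bn_0=O(R^{-1})$. Note that $M\bn_0\cdot\bn_0$ is odd in $y$.

\emph{Step 3: The flat estimate.} Consider the Fourier component of $w$ with frequency $\xi=(\xi_\vartheta,\xi_z)$. Since $w$ has zero average in $\theta$, $|\xi_\vartheta|\geq1/R$. If $e=(0,c_1,c_2)$ is a unit vector orthogonal to $\xi$, this component has the form $\curl(\phi e)+\chi e$ with $\phi=0$ for $y=\pm\frac\pi2$. Its energy minus its helicity is
\[
T_0:=\int\big(|\phi'|^2-|\phi|^2+|\xi|^2|\phi|^2+|\chi-\phi|^2\big)\,dy\,.
\]
If $\alpha\cos y$ is the projection of $\phi$ on $\cos y$, it follows that $|\xi||\alpha|\lesssim T_0^{1/2}$ and that the component equals $\alpha(c_2\bt_0-c_1\bn_0)$ up to an error $O(T_0^{1/2})$ in $L^2$. Writing $T_\xi$ for its contribution to $T$, we infer that $|c_2\alpha|\lesssim T_\xi^{1/2}$. As $|c_2||\xi|=|\xi_\vartheta|$, we get $|\alpha|^2\lesssim RT_\xi$. Summing over $\xi$,
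\[
\|w\|^2\lesssim R\,T(w)\,,\qquad \|w-b\,\bn_0\|^2\lesssim T(w)
\]
for some function $b(\vartheta,z)$. By parity, $\int Mw\cdot w$ vanishes when $w=b\,\bn_0$. Therefore
\[
\Big|\int Mw\cdot w\Big|\lesssim R^{-1}\|w\|\,T(w)^{1/2}\lesssim R^{-1/2}T(w)\,.
\]
For large $R$, \eqref{E.slab} gives $2\cQ_{u_0}(w)\geq\frac12T(w)\gtrsim R^{-1}\|w\|^2$.
\end{proof}

The channel $\Xi_0$ is now fixed, and constants may depend on it.

\section{Necklaces of critical channels}\label{S.neck}

For small $\delta$, choose $x_\delta\geq1/\delta$ such that property~(1) of Lemma~\ref{L.core} holds for $|x|\geq x_\delta$. Let $\cC_\delta$ be the class of channels that coincide with $\Xi_0$ for $|x|\leq x_\delta$, and that are vertically $\delta$-thin and contained in $\{|r-r_0|<\delta\}$ for $|x|\geq x_\delta$. We call the part $|x|\leq x_\delta$ the \emph{core}.

Given $\Xi_1,\dots,\Xi_n\in\cC_\delta$ and $\ell>x_\delta$, we form a closed channel, which we call a \emph{necklace}. We stack vertical translates of the pieces $\Xi_j|_{|x|\leq\ell}$ one above the other. We join them by vertically $O(\delta)$-thin pieces, by first interpolating to a straight strip and then varying its width and position slowly. Finally we close the channel by an $O(\delta)$-thin return leg along $r=R+3$, with two turns of bounded length.

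\subsection{Finite-dimensional reduction}

Let $\cX$ be the closure of the smooth profiles in $C^{2,1/2}(I,\RR^2)$. We say that an operator on $\cX$ has \emph{symbol} $q:I\to\Sym(2,\RR)$ if it differs from multiplication by $q$ by a compact operator. The eigenvalues of $q(s)$ belong to the essential spectrum, so $\sup|q|$ is bounded by the norm of the operator. If $q$ is positive definite, the operator is Fredholm of index zero.

We will use a theorem of Krein and Lax~\cite{Lax}: a bounded operator on $\cX$ that is symmetric for the $L^2$ product extends to $L^2_0$ with no increase of norm, and the extension is compact if the operator is compact on $\cX$.

Fix a smooth compactly supported function $\varpi(x,s)$ with $\langle\vp_0,\varpi\rangle=1$, and a nonzero function $0\leq b\in C^\infty_c(\RR)$. Let $\varpi_j,b_j$ be their copies in the $j$th core. On a necklace, or on a single channel in $\cC_\delta$ (where $n=1$), we consider the problem
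\begin{equation}\label{E.mod}
\cE(Y,P)=\sum_j\la_j\varpi_j\,,\qquad\langle Y-s,\varpi_j\rangle=t_j\,,\qquad Y(x,i)=i+\sum_j\tau_{ji}b_j(x)\quad(i=0,1)
\end{equation}
for the unknowns $Y$ and $\la_j$. The parameters $\tau$ move the walls, and we have a steady flow when all the $\la_j$ vanish.

\begin{lemma}\label{L.red}
For small $\delta$, and $(t,\tau,P)$ in a neighborhood of $(0,0,\Pl)$ that does not depend on $\delta$ or on the channel, problem~\eqref{E.mod} has a unique solution with $Y-s$ small in $C^{3,1/2}$. It satisfies $Y-s=O(\delta+|t|+|\tau|+\|P-\Pl\|_\cX)$, where $|\cdot|$ is the maximum norm, and is a $C^{10}$ function of the parameters with uniform bounds. Furthermore:
\begin{enumerate}
\item The $L^2$ gradient $\nabla\la_j\in\cX$ of $\la_j$ with respect to $P$, and the symbol $q_j$ of its derivative in $P$, are
\begin{equation}\label{E.grad}
\nabla\la_j(s)=\int\pd_{t_j}\big(\rho Y_s\big)\,dx\,,\qquad q_j(s)=-\int\pd_{t_j}\Big(\frac{\rho\otimes\rho}{\cL_{Y_sY_s}}\Big)\,dx\,.
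\end{equation}
\item As $\ell\to\infty$, the functions $\la_j$ and $\nabla\la_j$ of the necklace converge in $C^5$ to those of $\Xi_j$, which depend only on $(t_j,\tau_j,P)$. As $\delta\to0$, the function $\la$ of a channel in $\cC_\delta$ converges in $C^5$ to that of $\Xi_0$, uniformly over the class.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Xi_0$ the operator $L:C^{3,1/2}\to C^{1,1/2}$ is Fredholm of index zero, with kernel and cokernel spanned by $\vp_0$. So the linearization of~\eqref{E.mod} is invertible there. On the thin parts $L$ is close to $-r^{-1}\Delta$, which is invertible on the strip. Pasting these inverses with a slowly varying partition of unity gives an inverse on any of our channels. Its norm is uniformly bounded, because the norms are of supremum type. The implicit function theorem now gives the solution, and the convergence as $\delta\to0$.

By conjugation, the inverse is also bounded in spaces with a weight whose logarithm has small derivatives. Thus $Y_{t_j}$ decays exponentially away from the $j$th core. Likewise, the solutions on the necklace and on $\Xi_j$ solve the same equations for $|x|\leq\ell$, so they differ there by $O(e^{-c(\ell-|x|)})$, as do their derivatives in the parameters. To get the formula for $\nabla\la_j$, differentiate~\eqref{E.mod} in $P$ and pair the result with $Y_{t_j}$. Together with the two decay estimates, this formula proves~(2).

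To find the symbol we introduce $p:=\cL_{Y_s}=\rho\cdot P-\mathsf An\cdot n/(2Y_s^2)$, so that
\begin{equation}\label{E.Ys}
Y_s=\Big(\frac{\mathsf An\cdot n}{2(\rho\cdot P(s)-p)}\Big)^{1/2}\,.
\end{equation}
The profile does not depend on $x$. Differentiating the equation in $x$, the Schauder estimates show that $Y_x$ is as regular as $Y$. The equation expresses $p_s$ in terms of $P$, $Y$, $Y_x$ and the first derivatives of $Y$ and $Y_x$, and $p_x$ is a function of the same quantities. Hence $Y$, $Y_x$ and $p$ all have one derivative more than $P$. The same holds for their derivatives with respect to $t$ and $P$.

Now insert~\eqref{E.Ys} in the formula for $\nabla\la_j$. The variations of $Y,Y_x,p$ and of their $t_j$-derivatives contribute a compact operator, by this gain of regularity and the decay in $x$. What remains is the derivative of~\eqref{E.Ys} with respect to its explicit argument $P(s)$, which is $-\rho/\cL_{Y_sY_s}$. This gives $q_j$.
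\end{proof}

\begin{lemma}\label{L.neck}
If $\delta$, $|t|$, $|\tau|$ and $\|P-\Pl\|_\cX$ are small enough, independently of the necklace, then any smooth solution of~\eqref{E.mod} with $\la=0$ has all the properties in Proposition~\ref{P.exist}, except possibly that of being prestressed.
\end{lemma}

\begin{proof}
The conditions on $F$ and $H$ are open in $C^2$, and $C'$ is uniformly close to $1$. On any fixed compact part of a core, $a$ and $\sigma$ are close to those of $u_0$. Outside a large compact part of each core the channel is very thin. If $h$ is its local width, then $|\nabla\psi|\approx1/h$, the swirl is bounded, and the level curves of $\psi$ have curvature $o(1/h)$. By~\eqref{E.curl}, $\curl u=u+o(|u|)$ there. In addition, $\mathrm{II}(u,N\times u)$ is the difference of the principal curvatures times the product of the two principal components of $u$, up to a sign, so it is $o(|u|^2)$. Thus~\eqref{E.sigma} shows that $|a|^2/\sigma$ is close to $\frac12$. We conclude that $\sigma>0$ and $|a|^2\leq\frac34\sigma$ everywhere.

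Next we claim that, for any fixed $\Lambda$ and small enough parameters, $\cQ_u(w)\geq\frac12c_0\|w\|^2$ whenever $w\in\cW(\Omega)$ is supported in a horizontal slab of height $\Lambda$. Otherwise there is a sequence of counterexamples $w_i$ of unit norm, with parameters tending to zero. We translate them to a fixed slab. Along a subsequence, the part of the domain in the slab converges in measure to that of a translate of $\Omega_0$, or to the empty set, and $a\otimes a/\sigma$ converges in measure on the limit set. The fields $w_i$ converge weakly to some $w$ in the space $\cW$ of the limit domain. Helicity is weakly continuous on fields supported in a bounded set, because the Biot--Savart operator is compact there. Since the matrices $(1-c_0)\mathrm{Id}-a\otimes a/\sigma$ are nonnegative and bounded, lower semicontinuity gives
\[
\liminf\big(\cQ_u(w_i)-c_0\big)\geq\cQ_{u_0}(w)-c_0\|w\|^2\geq0\,,
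\]
which is a contradiction.

For a general $w$, take cutoffs $\chi_i(z)$ with $\sum\chi_i^2=1$ and $|\chi_i'|\lesssim1/\Lambda$, supported in slabs of height $\Lambda$ with bounded overlap. The fields $w_i:=\curl(\chi_iA_w)=\chi_iw+\nabla\chi_i\times A_w$ belong to $\cW(\Omega)$ and satisfy $\sum\cH(w_i)=\cH(w)$. As $\|A_w\|\leq2R\|w\|$, we obtain
\[
\cQ_u(w)=\sum_i\cQ_u(w_i)+O(\Lambda^{-1})\|w\|^2\geq\big(\tfrac12c_0-O(\Lambda^{-1})\big)\|w\|^2\,,
\]
and it suffices to have fixed $\Lambda$ large.
\end{proof}

\subsection{Folds of both signs}

A single channel is choked when $\la=\la_t=0$ and $\la_{tt}\neq0$. The sign of $\la_{tt}$ decides which profiles are excluded. To be able to choose this sign, we work near a cusp.

\begin{lemma}\label{L.cusp}
There are a ball $\cU\subset\cX$, as close to $\Pl$ as we wish, and an arbitrarily small $\delta$ such that, for $\Xi\in\cC_\delta$, $P\in\cU$ and small $\eta\in\RR$, the system
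\begin{equation}\label{E.tune}
\la=0\,,\qquad\la_t=0\,,\qquad\la_{tt}=\eta
\end{equation}
has a small nondegenerate solution $(t,\tau)\in\RR\times\RR^2$, given by the implicit function theorem as a function of $(P,\eta)$ and of the channel.
\end{lemma}

\begin{proof}
We first work on $\Xi_0$, and regard $\vp_0$ as a function on $D_0$. For $P=\Pl$ equation~\eqref{E.GS} is linear, so $\psi+\hat t\vp_0$ is a solution for all small $\hat t$. Hence $\la(t,0,\Pl)\equiv0$, and $\hat t$ is a local coordinate equivalent to $t$.

Pairing the $\tau_i$-derivative of~\eqref{E.mod} with $Y_t$ gives $\pd_{\tau_i}\la=\pm\int b\,\pd_tp\,dx$ along the wall $s=i$. Up to the factor $d\hat t/dt$ and a sign, this is
\[
j_i(\hat t):=\int_{s=i}b\,\frac{|\det D\Xi_0|}r\,\nabla(\psi+\hat t\vp_0)\cdot\nabla\vp_0\,dx\,.
\]
By Hopf's lemma, $\nabla\vp_0$ is a positive multiple of $\nabla\psi$ on one wall and a negative multiple on the other. So $j_0$ and $j_1$ span the affine functions of $\hat t$. By~\eqref{E.grad}, the derivative of $\la$ in the direction $P_1:=(0,\frac14(s-c)^4)$ is $d\hat t/dt$ times
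\[
-\int_{D_0}(\psi+\hat t\vp_0-c)^3\vp_0\,\frac{dr\,dz}r\,.
\]
This is a cubic polynomial in $\hat t$, and we choose $c$ so that it has no quadratic term.

As $\ep\to0$, the function $\ep^{-1}\la(t,\ep\tau',\Pl+\ep P_1)$ therefore converges in $C^5$ to a nonvanishing factor times the sum of a nonzero multiple of $\hat t^3$ and an affine function. The latter is parametrized bijectively by $\tau'$. For this limit, \eqref{E.tune} with $\eta=0$ has a nondegenerate solution. It persists for small $\ep$. We fix $\ep$, take a small ball $\cU$ around $\Pl+\ep P_1$, and then take $\delta$ small, using Lemma~\ref{L.red}(2).
\end{proof}

We fix $\cU$ and $\delta$ so that Lemma~\ref{L.neck} applies, and so that all the solutions above are small enough for the perturbation arguments in the Appendix. We write
\[
G_\Xi(P,\eta)\in\cX
\]
for the gradient $\nabla\la$ evaluated at the solution of~\eqref{E.tune}. Its derivative in $P$ differs from $D_P\nabla\la$ by an operator of finite rank, so it has the same symbol. The next result, proved in the Appendix, says that these gradients are very rich as $\Xi$ varies.

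\begin{proposition}\label{P.rich}
There are a smooth profile $P_0\in\cU$ and a linear space $\cV$ of $C^1$ maps $g:\cU\to\cX$, whose derivatives have symbols, such that:
\begin{enumerate}
\item Near any point of $\cU$, each $g\in\cV$ is a $C^1$-limit of finite sums $\sum_j\mu_j(P)\,G_{\Xi_j}(P,0)$, with $\Xi_j\in\cC_\delta$ and scalar $C^1$ functions $\mu_j$.
\item Any smooth $f:I\to\RR^2$ with $\int f\,ds=\int sf\,ds=0$, regarded as a constant map on $\cU$, is a $C^1$-limit of elements of $\cV$.
\item The functions $g(P_0)$ are smooth, and the pairs formed by $\int s\,g(P_0)\,ds$ and the symbol of $Dg(P_0)$ are dense in $\RR^2\times C(I,\Sym(2,\RR))$.
\end{enumerate}
\end{proposition}

By (2) and (3), the set $\{g(P):g\in\cV\}$ is dense in $\cX$ for all $P$ near $P_0$. By (1), the functions $G_\Xi(P,0)$ then span a dense subspace.

\subsection{Proof of Proposition~\ref{P.exist}}

\emph{Step 1: A linear relation with positive symbol.} By Proposition~\ref{P.rich}(3) there is $g\in\cV$ such that $\int s\,g(P_0)\,ds=0$ and $Dg(P_0)$ has a positive definite symbol. This operator is Fredholm of index zero. By density, there are finitely many $g_i\in\cV$ and linear functionals $l_i$ such that
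\[
P\mapsto g(P)+\sum_il_i(P-P_0)\,g_i(P)-g(P_0)
\]
has an invertible derivative at its zero $P_0$. Using~(2), we replace the constant $g(P_0)$ by a close element of $\cV$. The new map has a nondegenerate zero near $P_0$, and around that point we approximate it using~(1). In this way we find channels $\Xi_1,\dots,\Xi_n$ and functions $\mu_j$ such that
\begin{equation}\label{E.rel}
\sum_j\mu_j(P)\,G_{\Xi_j}(P,\eta_j)=0
\end{equation}
has, for $\eta_j=0$, a nondegenerate solution $P_*$ near $P_0$, at which the derivative has a positive definite symbol. These properties are stable under small changes of $\mu_j$ and $\eta_j$. We may thus assume first that $\mu_j(P_*)\neq0$, and then that $\mu_j(P_*)\eta_j>0$ for all $j$.

\emph{Step 2: Coercivity.} Regard $\la_j$ as a function of $(t_j,P)$, with $\tau_j$ frozen at the value given by~\eqref{E.tune}, and freeze $\mu_j=\mu_j(P_*)$. For a constant $M$, consider the quadratic form
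\begin{equation}\label{E.B}
B:=D^2\Big(\sum_j\mu_j\la_j\Big)+M\sum_j(D\la_j)^2
\end{equation}
on $\RR^n\times L^2_0$. With $G_j:=G_{\Xi_j}(P_*,\eta_j)$, it reads
\[
B(\dot t,\dot P)=\sum_j\mu_j\big(\eta_j\dot t_j^2+2\dot t_j\langle\pd_t\nabla\la_j,\dot P\rangle+\langle D_P\nabla\la_j\,\dot P,\dot P\rangle\big)+M\sum_j\langle G_j,\dot P\rangle^2\,.
\]
Since $\mu_j\eta_j>0$, we can minimize over $\dot t$. The result is $\langle T\dot P,\dot P\rangle+M\sum\langle G_j,\dot P\rangle^2$, where $T$ is symmetric and has the positive definite symbol found in Step~1. By the Krein--Lax theorem, $T$ is a compact perturbation of a coercive operator on $L^2_0$.

The functions $G_\Xi(P_*,0)$ span a dense subspace of $L^2_0$. Hence there are finitely many further channels $\Xi_i$ and a constant $M$ such that
\[
\langle T\dot P,\dot P\rangle+M\sum_i\langle G_{\Xi_i}(P_*,0),\dot P\rangle^2
\]
is coercive. We add these channels to our list. We give them a value $\eta_i>0$ so small that coercivity is preserved, and then a constant multiplier $\mu_i>0$ that is much smaller still. The solution of~\eqref{E.rel} persists and moves by $O(\max\mu_i)$. After minimizing over the new variables $\dot t_i$, the new terms in $D^2\sum\mu_j\la_j$ are $O(\mu_i/\eta_i)$. So for the enlarged list, whose length we still call $n$, equation~\eqref{E.rel} has a nondegenerate solution, all $\mu_j\neq0$, the symbol $\sum\mu_jq_j$ is positive definite, and $B$ is coercive.

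\emph{Step 3: Gluing.} On a necklace built from $\Xi_1,\dots,\Xi_n$, consider the following system for $(t,\tau,P)\in\RR^n\times\RR^{2n}\times\cX$:
\begin{equation}\label{E.glue}
\la_j=0\,,\qquad\sum_i\mu_i(P)\,\pd_{t_i}\la_j=0\,,\qquad\pd_{t_j}^2\la_j=\eta_j\quad(1\leq j\leq n)\,,\qquad\sum_i\mu_i(P)\nabla\la_i=0\,.
\end{equation}
As $\ell\to\infty$ it converges in $C^1$ to a system equivalent to~\eqref{E.tune} and~\eqref{E.rel}, which has a nondegenerate solution. So~\eqref{E.glue} has a nearby solution for large $\ell$. At this solution $\sum\mu_jq_j$ is still positive definite. The form~\eqref{E.B} is still coercive too, because by the Krein--Lax theorem the convergence of the Hessians as operators on $\cX$ implies their convergence on $L^2_0$.

Fix such an $\ell$, freeze $\tau$ and $\mu_j$, and set $\vp:=\sum\mu_jY_{t_j}$. The first two equations in~\eqref{E.glue} say that $\cE(Y,P)=0$ and $L\vp=0$. The last one says that $\int(\rho\vp)_s\,dx=0$ for all $s$.

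\emph{Step 4: Smoothness.} Suppose that $P\in C^{k,1/2}$ with $k\geq2$. As in the proof of Lemma~\ref{L.red}, the functions $Y,Y_x,p$ and their derivatives along $\sum\mu_j\pd_{t_j}$ belong to $C^{k+1,1/2}$. Substituting~\eqref{E.Ys} in the last equation of~\eqref{E.glue}, we can write it locally as $\Phi(s,P(s))=0$ with $\Phi\in C^{k+1,1/2}$. The derivative of $\Phi$ in its second argument is the invertible matrix $\sum\mu_jq_j(s)$, so $P\in C^{k+1,1/2}$. By induction, $P$, $Y$ and $\vp$ are smooth.

\emph{Step 5: Conclusion.} The two equations for $\vp$ in Step~3 say precisely that $\cG=\langle\cE,\vp\rangle$ has a critical point at $(Y,P)$. Since $\langle\varpi_j,\vp\rangle=\mu_j$, the value of $\cG$ on the solutions of~\eqref{E.mod} is $\sum\mu_j\la_j$. Thus
\[
D^2\cG\big(DY(\dot t,\dot P),\dot P\big)=D^2\Big(\sum\mu_j\la_j\Big)(\dot t,\dot P)\,.
\]
The linearization of~\eqref{E.mod} is also invertible from $H^1_0\times\RR^n$ to $H^{-1}\times\RR^n$, being Fredholm of index zero and injective. So $DY$ extends to a bounded map $\RR^n\times L^2_0\to H^1_0$, and the identity extends as well. If $(\dot Y,\dot P)$ is in the kernel of $D\cE$ and $\dot t_j:=\langle\dot Y,\varpi_j\rangle$, then $\dot Y=DY(\dot t,\dot P)$ and $D\la_j(\dot t,\dot P)=0$. Hence
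\[
D^2\cG(\dot Y,\dot P)=B(\dot t,\dot P)\gtrsim|\dot t|^2+\|\dot P\|_{L^2}^2\gtrsim\|\dot Y\|_{H^1}^2+\|\dot P\|_{L^2}^2\,.
\]
The solution is prestressed, and the remaining assertions follow from Lemma~\ref{L.neck}.\qed

\appendix

\section{Thin periodic channels}

Here we prove Proposition~\ref{P.rich}. A \emph{periodic tail} is a channel $\Gamma$, periodic in $x$ up to a vertical translation, that coincides for large positive $x$ with some element of $\cC_\delta$. We write $S:=\sin\pi s$, and $\langle\cdot\rangle$ for the mean over a period in $x$.

On $\Gamma$ there is a unique periodic solution $Y_\Gamma(P)$ close to $s$. Its linearized operator $L_\Gamma$ is a small periodic perturbation of a multiple of the Dirichlet Laplacian on the strip, whose exponents are $\pm\pi,\pm2\pi,\dots$. We use the following standard consequences (see~\cite{Ku} for the general theory).
\begin{itemize}
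\item There are positive solutions $\vp_\pm$ of $L_\Gamma\vp=0$ such that $e^{\mp\kappa x}\vp_\pm$ is periodic, with $\kappa=\kappa(P)$ close to $\pi$. We normalize them by $\int\langle e^{\mp\kappa x}\vp_\pm\rangle S\,ds=\frac12$.
\item $L_\Gamma$ is invertible in H\"older spaces with weight $e^{cx}$ if $|c|\leq3$ or $3.5\leq|c|\leq6$. Solutions with the same source in the two ranges differ by a multiple of $\vp_\pm$.
\item All these objects depend regularly on $P$.
\end{itemize}

As $\vp_-\vp_+$ is periodic, there is a unique periodic function $\chi$, vanishing on the walls, such that
\begin{equation}\label{E.family}
Y=Y_\Gamma+t_-\vp_-+t_+\vp_++t_-t_+\chi
\end{equation}
solves $\cE=0$ modulo $t_-^2$ and $t_+^2$. Denoting by $\pd_{-+}$ the mixed derivative at $t_\pm=0$, we define
\begin{equation}\label{E.gGamma}
g_\Gamma(P):=\big\langle\pd_{-+}(\rho Y_s)\big\rangle\,,\qquad q_\Gamma(P):=-\Big\langle\pd_{-+}\frac{\rho\otimes\rho}{\cL_{Y_sY_s}}\Big\rangle\,.
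\end{equation}
The argument based on~\eqref{E.Ys} shows that $q_\Gamma$ is the symbol of $Dg_\Gamma$. By elliptic regularity, $g_\Gamma(P)$ is smooth when $P$ is. We let $\cV$ be the span of the maps $g_\Gamma$.

\subsection{Proof of (1)}

Let $\Xi\in\cC_\delta$ end in $\Gamma$, and let $\ell$ be a large multiple of the period. We deform one wall by imposing the condition $Y(x,1)=1+\ep b(x-\ell)$ near $x=\ell$. For small $\ep$ this amounts to replacing $\Xi$ by another channel $\Xi^\ep\in\cC_\delta$. We will compute $\pd_\ep G_{\Xi^\ep}$ at $\ep=0$. Below, $O(w)$ stands for a function whose quotient by $w$ is bounded in the H\"older norm, uniformly in $\ell$, together with its derivatives of order at most five in $(t,\tau,P)$.

For large $x$, the difference $Y-Y_\Gamma$ solves a homogeneous linear equation close to the Laplace equation, so it is $O(e^{-3x})$. Hence the coefficients of $L-L_\Gamma$ are $O(e^{-3x})$ as well, and
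\[
Y_t=c_-\vp_-+O(e^{-(\kappa+1)x})\qquad(x\geq0)\,,
\]
while $Y_t=O(e^{-3|x|})$ for $x\leq0$. Similarly, let $V$ be the bounded solution of $L_\Gamma V=0$ on the whole strip with boundary values $0$ and $b$. Then $V=c_+\vp_++O(e^{(\kappa+1)x})$ for $x\leq0$.

The constants $c_\pm$ are nonzero when $(t,\tau)$ solves~\eqref{E.tune}. Indeed, in that case $LY_t=0$. On a large compact part of the core $Y_t$ is $C^1$-close to $\vp_0$, and therefore positive. Beyond that part $L$ is close to $-r^{-1}\Delta$, so it satisfies the maximum principle and has the subsolution $e^{-3.5x}S^{1.1}$, because $3.5^2>1.1\pi^2$. Thus $Y_t\gtrsim e^{-3.5x}S^{1.1}$, which rules out $c_-=0$. The same argument applies to $V>0$.

Let $\zeta(x)$ be a fixed cutoff that is supported in the periodic part and equals $1$ for large $x$. The function $Y_\ep-\zeta V(x-\ell)$ solves the linearization of~\eqref{E.mod} with zero boundary data and a source $O(e^{-\kappa\ell}e^{x_+})$, where $x_+:=\max(x,0)$. The weight $e^{x_+}$ is in the range of invertibility, so
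\[
Y_\ep=\zeta\,V(x-\ell)+O(e^{-\kappa\ell}e^{x_+})\,,\qquad\la_\ep=O(e^{-\kappa\ell})\,.
\]
Note that $\vp_+(x-\ell)=e^{-\kappa\ell}\vp_+(x)$. Let $\zeta_\ell$ be a smoothed indicator function of $[0,\ell]$, and $w_\ell:=e^{-c|x|}+e^{-c|x-\ell|}$ with $c>0$ small. The above expansions give
\[
e^{\kappa\ell}\,Y_tY_\ep=c_-c_+\,\zeta_\ell\,\vp_-\vp_++O(w_\ell)\,,
\]
and likewise for products of their derivatives. These products form the source in the equation for $Y_{t\ep}$. Inverting with the weight $w_\ell$, we get
\[
e^{\kappa\ell}\,Y_{t\ep}=c_-c_+\,\zeta_\ell\,\chi+O(w_\ell)\,.
\]
Comparing~\eqref{E.grad} with~\eqref{E.gGamma}, we conclude that $e^{\kappa\ell}\pd_\ep\nabla\la=c_-c_+\ell\,g_\Gamma+O(1)$.

Finally, the solution $(t,\tau)$ of~\eqref{E.tune} has $\ep$-derivative $O(e^{-\kappa\ell})$, because this is the size of $\la_\ep$, $\la_{t\ep}$ and $\la_{tt\ep}$. Therefore
\[
\frac{e^{\kappa\ell}}{c_-c_+\ell}\;\pd_\ep G_{\Xi^\ep}(P,0)\big|_{\ep=0}=g_\Gamma(P)+O(1/\ell)
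\]
in $C^1$, locally in $P$. Replacing the derivative by a difference quotient proves~(1).

\subsection{Proof of (2)}

Fix three distinct radii $r_1,r_2,r_3$ within distance $\delta/2$ of $r_0$. For $r_*$ among them and $\xi\neq0$, consider the conformal channel
\[
z+i(r-r_*)=h\Big(x+iy+\frac{\ep}{i\xi}e^{i\xi(x+iy)}\Big)\,.
\]
It is a periodic tail if $h$ is small and $\ep$ is small in terms of $\xi$. Here $\mathsf A=r^{-1}\mathrm{Id}$ and $\rho=h^2\Theta\,\be(r)$, where
\[
\Theta=1+2\ep e^{-\xi y}\cos\xi x+\ep^2e^{-2\xi y}\,.
\]
As $h\to0$, the family~\eqref{E.family} tends to the one that describes the harmonic functions
\[
\psi=y-(t_-e^{-\pi x}+t_+e^{\pi x})\sin\pi y\,.
\]
For a test function $f$ we have $\int f(s)\Theta Y_s\,ds=\int f(\psi)\Theta\,dy$, and $\pd_{-+}f(\psi)=f''S^2$. Hence, with $\be:=\be(r_*)$,
\begin{equation}\label{E.lim1}
h^{-2}g_\Gamma\to\big(\langle\Theta\rangle S^2\big)''\,\be\qquad\text{in }C^1(\cU,\cX)\,.
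\end{equation}
The functions $\langle\Theta\rangle=1+\ep^2e^{-2\xi s}$ span a dense subspace of $C^\infty(I)$. Any smooth function with zero mean and zero first moment is the second derivative of a function vanishing to second order at both endpoints, that is, of a smooth multiple of $S^2$. Since $\be(r_1)$ and $\be(r_2)$ are linearly independent, (2) follows.

\subsection{Proof of (3)}

Let $P$ be smooth, and let $\mathcal Z$ be the closed span of the pairs $(\int s\,g_\Gamma(P)\,ds,\,q_\Gamma(P))$. We show that $\mathcal Z$ is the whole space provided that $P$ avoids the zero sets of three nonzero polynomial functionals. Such profiles are dense, so this is enough.

\emph{Step 1: Two limits.} For the above channels, $\cL_{Y_sY_s}=|\nabla\psi|^2/(rY_s)$, the gradient being taken in $(x,y)$. A direct expansion of the limiting family gives
\[
\pd_{-+}\frac{f(\psi)}{|\nabla\psi|^2}=S^2f''-4SS'f'+(6S'^2+2\pi^2S^2)f=S^4\Big(\frac f{S^2}\Big)''\,.
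\]
Consequently,
\begin{equation}\label{E.lim2}
h^{-4}q_\Gamma\to-r_*\,S^{-2}\big(\langle\Theta^2\rangle S^4\big)''\,\be\otimes\be\,,\qquad\langle\Theta^2\rangle=1+4\ep^2e^{-2\xi s}+\ep^4e^{-4\xi s}\,.
\end{equation}
Next, $\int s\,g_\Gamma\,ds=\int\langle\rho\,\pd_{-+}\psi\rangle\,dy$. Differentiating $\Div(\mathsf A\nabla\psi)=\rho\cdot P'(\psi)$, we see that to leading order $\Delta\pd_{-+}\psi=r_*h^2\Theta S^2\,\be\cdot P'''$. If $\mathsf G$ denotes the inverse of $-\Delta$ on periodic functions with Dirichlet conditions, we obtain
\begin{equation}\label{E.lim3}
h^{-4}\int s\,g_\Gamma\,ds\to-r_*\,\be\int\langle\Theta\,\mathsf G\Theta\rangle\,S^2\,\be\cdot P'''\,ds\,.
\end{equation}
The pair formed by the limits~\eqref{E.lim3} and~\eqref{E.lim2} is a polynomial in $\ep$, so all its coefficients belong to $\mathcal Z$.

\emph{Step 2: The first component.} Take the coefficient of $\ep^2$ at frequency $\xi$, and subtract four times the coefficient of $\ep^4$ at frequency $\xi/2$. The symbols cancel. In~\eqref{E.lim3}, $\langle\Theta\mathsf G\Theta\rangle$ is replaced by a function
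\[
k_\xi\geq\mathsf G(e^{-2\xi s})-4e^{-\xi s}\,\mathsf G(e^{-\xi s})\,,
\]
since the omitted terms are nonnegative. At $s=\frac12$ the first term is of order $\xi^{-2}$ and the second is exponentially small, so $k_\xi\not\equiv0$ for large $\xi$. Fix such a $\xi$. Our first two conditions on $P$ are
\[
\int k_\xi\,S^2\,\be(r_i)\cdot P'''\,ds\neq0\,,\qquad i=1,2\,.
\]
They ensure that $\RR^2\times\{0\}\subset\mathcal Z$.

\emph{Step 3: Reduction to six dimensions.} By the Hahn--Banach theorem, it remains to show that a symmetric matrix of measures $\nu$ on $I$ that annihilates all the symbols $q_\Gamma(P)$ is zero. By~\eqref{E.lim2}, each scalar measure $\nu\be(r_i)\cdot\be(r_i)$ annihilates $S^{-2}(fS^4)''$ for all smooth $f$. Taking $f$ with compact support, we see that on $(0,1)$ this measure has a density in
\[
\mathcal N:=\{(c_1+c_2s)S^2:c_1,c_2\in\RR\}\,.
\]
Such densities annihilate $S^{-2}(fS^4)''$ for every $f$, and this function equals $12\pi^2f$ at the endpoints. So there are no atoms. As the three matrices $\be(r_i)\otimes\be(r_i)$ form a basis, $\nu$ belongs to the six-dimensional space of symmetric matrices with entries in $\mathcal N$. We will eliminate this space using straight channels.

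\emph{Step 4: A scalar model.} Consider the Lagrangian $(1+Y_x^2)/(2Y_s)+B(s)Y_s$ in a straight strip of width $h$. Its parallel solution is $Y_s=1/U$, where $U:=\sqrt{2(B-p)}$ and the constant $p<\min B$ is related to the width by $h=\int ds/U$. Here $\vp_\pm=e^{\pm\kappa x}\phi(s)$, and $(\kappa^2,\phi)$ is the first Dirichlet eigenpair of
\[
\Pi=U^3\phi'\,,\qquad\Pi'=-\kappa^2U\phi\,.
\]
The equation for $\chi=\chi(s)$ says that $\pd_{-+}\big((1+Y_x^2)/Y_s^2\big)$ is constant. Thus $\chi'=3\Pi^2U^{-5}-\kappa^2\phi^2U^{-1}+cU^{-3}$, where $c$ is fixed by $\int\chi'=0$. The symbol~\eqref{E.gGamma} is then
\[
q_{B,p}=-\pd_{-+}\frac{Y_s^3}{1+Y_x^2}=-15\,\Pi^2U^{-7}+\kappa^2\phi^2U^{-3}-3c\,U^{-5}\,.
\]
This formula makes sense for bounded measurable $B$. It is analytic in $p$ and continuous under bounded almost everywhere convergence of $B$, as long as $U$ stays bounded below.

We claim that, for some smooth $B$, no nonzero element of $\mathcal N$ is orthogonal to all the $q_{B,p}$. Take $0<d_2\ll d_1\ll1$, and intervals $I_1,I_2$ of lengths $d_1^6,d_2^6$ centered at $\frac13,\frac23$. Let $B$ be $-1$ on $I_1$, $-1-d_1^2/4$ on $I_2$ and $0$ elsewhere. Choose $p_i$ so that $U=d_i$ on $I_i$. As $d_1\to0$ and $d_2/d_1\to0$, for both choices the functions $U^j$ with $-5\leq j\leq1$ converge in $L^1$ to constants. So $c$ stays bounded and $\Pi$ converges uniformly to a nonzero multiple of $\cos\pi s$. The term $U^{-7}$ then shows that $d_iq_{B,p_i}$ converges to a nonzero multiple of the Dirac mass at the center of $I_i$. These two masses are independent on $\mathcal N$, and independence survives a smoothing of $B$. This proves the claim. By analyticity in $p$, it remains true when $p$ is restricted to a neighborhood of $-\infty$, that is, when $h$ is small.

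\emph{Step 5: Straight channels.} For the tails $z+i(r-r_i)=h(x+iy)$ we have
\[
q_\Gamma(P)=h^4\,\hat q_i(h,h^2P)\,,
\]
with $\hat q_i$ analytic near the origin. After rescaling lengths, $\hat q_i(0,h^2P)$ is a nonzero multiple of $\be(r_i)\otimes\be(r_i)$ times the symbol of the scalar model of width $h$ with profile $r_i^2F-H$. Regard $q_\Gamma(P)$ as a functional on the six-dimensional space of Step~3, and expand it in powers of $h$. The coefficient of $h^{4+2j}$ is a polynomial in $P$ of degree at most $j$, and its part of degree $j$ comes from $\hat q_i(0,h^2P)$.

Take $P=(B,0)$, with $B$ as in Step~4. The factors $r_i^2$ only rescale $h$, so these leading parts span the dual space as $i$ and $j$ vary. Hence some $6\times6$ determinant of the coefficients is a polynomial in $P$ whose leading part is not zero. Our third condition is that this determinant does not vanish at $P$. Then a matrix $\nu$ that annihilates $q_\Gamma(P)$ for all small $h$ is zero, and the proof of Proposition~\ref{P.rich} is complete.\qed

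\end{document}
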